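# The Resolvent on Stratified Spaces and Application to Schrödinger and Wave Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Laplacian near the spectrum on compact stratified spaces of arbitrary depth, with non-product iterated conic metrics whose links vary along the strata. We dominate the imaginary part of the resolvent by positive operators that disperse at the Euclidean rate. As an application, the Strichartz estimates for the Schrödinger and wave equations, endpoints included, and Sogge's spectral cluster bounds hold with the same exponents as on closed manifolds.

## 1. Introduction

Let $X$ be a compact connected stratified space of dimension $n\ge2$, with a smooth metric $g$ on its regular part. Our assumptions are recursive in the depth. A space of depth zero is a closed Riemannian manifold, and in general:

- $X$ has a finite atlas whose singular charts have the form $B\times C(Z)$. Here $B$ is a ball (possibly a point) with coordinates $y$, and $C(Z)$ is a truncated cone with radial variable $x$. The link $Z$ is a compact connected space of lower depth and positive dimension.
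- In each singular chart,
$$g=dx^2+k(x,y,dy)+x^2h(x,y).\tag{1.1}$$
- $h(x,y)$ is a family of metrics of the same kind on $Z$. It is smooth, meaning that its coefficients in a fixed atlas are jointly smooth in the parameters, up to $x=0$.
- $k$ is smooth up to $x=0$, and the stratum is totally geodesic: $\partial_xk|_{x=0}=0$.
- If $Z$ is a circle, then $h=a^2d\varphi^2$, and $a$ and $k$ are smooth functions of $(x^2,y)$.

These are iterated edge metrics in the sense of [1, 2]. The class contains the non-product conic metrics of Chen [10] in dimensions $n\geq3$, edges with variable links or cone angles, and corners of any depth where such edges meet. We assume nothing about the geodesics of $X$ or of its links.

Let $\Delta\ge0$ be the Friedrichs Laplacian. We write $\Lambda=(1+\Delta)^{1/2}$, and $\mathcal D^s$ for the domain of $\Lambda^s$, with norm $\|\cdot\|_s$. Unlabelled norms are $L^2$ norms, and $T[F]=\langle TF,F\rangle$.

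### 1.1. The resolvent

Chen [10] approaches Strichartz estimates by constructing the resolvent kernel near an isolated tip. On a stratified space a ray can graze an edge, or be diffracted many times in an arbitrarily short interval. Moreover, the Euclidean dispersive estimate already fails on some exact cones; see [16] and the references there. We therefore seek an upper bound, rather than a formula, for
$$\mathcal N(E)=\operatorname{Im}(\Delta-E-i\Lambda)^{-1}=\frac{\Lambda}{(\Delta-E)^2+\Lambda^2},\qquad E\in\mathbb R.$$

**Definition 1.** A *dispersive form of size $\kappa$* on a Riemannian $n$-manifold is a family $\mathcal M(E)=\int e^{i\tau E}\mathcal K(\tau)\,d\tau$, where:

- $\mathcal K(\tau)$ is a bounded, weakly continuous family of operators on $L^2$, compactly supported in $\tau$;
- $\mathcal K(-\tau)=\mathcal K(\tau)^*$ and $\|\mathcal K(0)\|\lesssim1$;
- for $\tau,\lambda>0$ and $s\in\mathbb R$,
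$$\|\mathcal K(\tau)\|_{L^1\to L^\infty}\lesssim\kappa\tau^{-n/2},\qquad\Big\|\int_0^\infty e^{i\tau\lambda^2}\tau^{\frac{n-1}2+is}\mathcal K(\tau)\,d\tau\Big\|_{L^1\to L^\infty}\lesssim\frac{\kappa\langle s\rangle}{\lambda}.\tag{1.2}$$

**Theorem 2.** There are finitely many model manifolds $M$ with the following properties. For each $M$ and each dyadic $\mu\ge1$, there is a linear map $P_\mu$ from functions on $X$ to functions on $M$, and
$$\sum_\mu\|P_\mu F\|_{L^{r'}}^2\le C_r\|F\|_{L^{r'}}^2,\qquad2\le r<\infty.\tag{1.3}$$
There are nonnegative dispersive forms $\mathcal M_{j,\mu}$ on $M$, of size $2^{-j/2}$ with uniform constants, such that for all $E\in\mathbb R$,
$$\mathcal N(E)[F]^{1/2}\lesssim\sum_M\sum_{j\ge0}\Big(\sum_\mu\mathcal M_{j,\mu}(E)[P_\mu F]\Big)^{1/2}.\tag{1.4}$$

### 1.2. The Schrödinger and wave equations

Put $\gamma=\frac12-\frac1r$.

**Theorem 3.** (i) Let $q\ge2$, $2<r<\infty$ and $2/q=n\gamma$. Then
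$$\|u\|_{L^q(\mathbb R;L^r(X))}\lesssim\|u\|_{L^2(\mathbb R;\mathcal D^{1/2})}+\|(i\partial_t+\Delta)u\|_{L^2(\mathbb R;\mathcal D^{-1/2})}.\tag{1.5}$$
In particular, there is no loss at frequency $\lambda$ on time intervals of length $1/\lambda$, and
$$\|e^{it\Delta}f\|_{L^q([0,1];L^r(X))}\lesssim\|f\|_{1/q}.$$

(ii) Let $q\ge2$, $2<r<\infty$ and $2/q\le(n-1)\gamma$. Then
$$\|e^{it\sqrt\Delta}f\|_{L^q([0,1];L^r(X))}\lesssim\|f\|_{n\gamma-1/q}.$$

(iii) For $\lambda\ge1$ and $2\le r\le\infty$,
$$\|\mathbf 1_{[\lambda,\lambda+1]}(\sqrt\Delta)\|_{L^2\to L^r}\lesssim\lambda^{\max\{\frac{n-1}2\gamma,\ n\gamma-\frac12\}}.$$

**Corollary 4.** Let $\mathcal X$ satisfy the same local assumptions and be Euclidean outside a compact set. Suppose that
$$\|\chi e^{it\Delta}f\|_{L^2([0,1];\mathcal D^{1/2})}\lesssim\|f\|$$
for every compactly supported cutoff $\chi$. Then $\|e^{it\Delta}f\|_{L^q([0,1];L^r(\mathcal X))}\lesssim\|f\|$ for all $(q,r)$ as in (i).

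Chen [10, Theorem 2] uses this local smoothing estimate, due to Baskin and Wunsch [5], to prove Strichartz estimates with a loss caused by the dependence of $h$ on $x$. He suggests that the loss cannot be avoided. Corollary 4 removes it.

The exponents in Theorem 3 are those of closed manifolds; see [9, 20]. Earlier singular cases include:

- flat cones and polygons [4, 6, 7, 8, 13];
- exact cones over smooth links [23];
- the related flat model with a partial inverse-square potential [24].

These all rest on separation of variables. Propagation of singularities on edge manifolds was studied in [18]. To our knowledge, none of (i)–(iii) was known for an edge with variable coefficients, even in depth one. We do not treat metrics with cross terms between base and link.

The condition $\partial_xk|_{x=0}=0$ cannot simply be dropped, because of the usual whispering gallery modes. Take $g=dx^2+(1-x)^2dy^2+b(x)^2h$ on $(0,1)\times S^1\times Z$, with $b>0$ equal to $x$ near $0$ and constant near $1$. A trial function supported in $x\approx N^{-2/3}$ shows that the lowest eigenvalue on the mode $e^{iNy}$ is at most $N^2+CN^{4/3}$. Since $(1-x)^{-2}\ge1+2x$, half the mass of the eigenfunction lies in $x\lesssim N^{-2/3}$. Its $L^r$ norm is therefore $\gtrsim N^{2(n-1)\gamma/3}$, which contradicts (iii) for $2<r\le\frac{2(n+1)}{n-1}$.

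The proof of Theorem 2 never constructs a diffracted wave. It has four steps.

- A commutator argument, inductive in the depth, bounds the total angle travelled in the links. This localizes the problem to a sector.
- In a sector, geodesics that travel a small angle have no conjugate points, however close they come to the strata.
- Fix the angular frequency $\mu$ in the deepest link. Waves whose normalized speed exceeds $\mu^2$ satisfy a better estimate, which can be summed.
- The remaining waves need only be followed across $O(\log\mu)$ dyadic scales. There, a Hadamard parametrix has errors that are a negative power of $\mu$.

We borrow several ideas. Commutants that are analytic functions of the dilation generator appear in Soffer [19]. Combining local smoothing with a damped outgoing parametrix follows Staffilani–Tataru [21] and Tataru [22]. Passing from Schrödinger to wave decay by subordination follows [11].

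### Outline

Section 2 introduces the models and studies their geodesics. Section 3 proves the smoothing estimate, and Section 4 microlocalizes it. The parametrices are built in Section 5. Section 6 proves Theorem 2, and Section 7 gives the applications.

## 2. The flag models

Put $Z_0=X$. Choose a chart of $Z_0$, then a chart of its link $Z_1$, and so on, until an ordinary chart of some $Z_d$ is reached. This gives coordinates
$$z_l=(y_l,x_{l+1})\quad(l<d),\qquad z_d=y_d,\qquad\dim y_d\ge1.$$
With $\rho_0=1$ and $\rho_l=x_1\cdots x_l$, the metric is
$$g=\sum_{l=0}^d\rho_l^2g_l,\qquad g_l=dx_{l+1}^2+k_l(z_0,\dots,z_l;dy_l),\qquad\partial_{x_{l+1}}k_l=O(x_{l+1}).\tag{2.1}$$
There is no $dx$ term in $g_d$.

We extend the $k_l$ to all $y$ and all $x\ge0$, keeping (2.1), uniform positivity and bounded derivatives. We call the result a *flag model*. Only a region where the $x_l$ are bounded will be used.

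Along a geodesic put $m=|\dot z|$. The Euler–Lagrange equations give
$$\tfrac d{dt}(\rho_{l-1}^2\dot x_l)=O(\rho_{l-1}^2x_lm^2),\qquad\tfrac d{dt}(\rho_l^2k_l\dot y_l)=O(\rho_l^2m^2).$$
Since $\ddot\rho_l/\rho_l=\ddot\rho_{l-1}/\rho_{l-1}+\rho_{l-1}^{-2}x_l^{-1}\frac d{dt}(\rho_{l-1}^2\dot x_l)$, we obtain
$$\ddot\rho_l=O(m^2)\rho_l,\qquad\ddot y_l=-2(\dot\rho_l/\rho_l)\dot y_l+O(m^2).\tag{2.2}$$

Call a geodesic segment *short* if $\int m\,dt<\delta_0$.

**Lemma 5.** If $\delta_0$ is small enough, two points are joined by at most one short geodesic. Along a short geodesic, the Jacobian $\Theta$ of the exponential map lies in $[\frac12,2]$.

*Proof.* Parametrize by $[0,1]$. The symbol of the Laplacian of $Z_l$ is
$$M_l=\rho_l^2\sum_{j\ge l}\rho_j^2g_j[\dot z_j].$$
The Hamiltonian is $\rho_l^{-2}M_l$ plus a function of the variables of levels below $l$. Hence $\dot M_l=O(m)M_l$, so $M_l$ is constant up to a factor $1+O(\delta_0)$. Also $m\approx\sum_l\rho_l^{-2}M_l^{1/2}$.

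Let $\eta(T)=\int_0^TT^{-1}t(T-t)m^2\,dt$, and let $\ell$ be the affine function that agrees with $\rho_l$ at $0$ and $T$. The Dirichlet Green function of $[0,T]$ satisfies $G(t,s)\ell(s)\le T^{-1}s(T-s)\ell(t)$. So (2.2) gives $|\rho_l/\ell-1|\lesssim\eta(T)$ as long as $\eta(T)$ is small.

We have $\int_s^t\ell^{-2}=(t-s)/(\ell(s)\ell(t))$. Shortness therefore gives $TM_l^{1/2}\lesssim\delta_0\ell(0)\ell(T)$, and so $T^{-1}t(T-t)m\lesssim\delta_0$. This yields $\eta(T)\lesssim\delta_0^2$. By continuity in $T$,
$$\rho_l=(1+O(\delta_0))\ell_l,\qquad t(1-t)m\lesssim\delta_0\qquad\text{on }[0,1],\tag{2.3}$$
where $\ell_l$ is the affine interpolant. Note that $\ell_l/t$ decreases and $\ell_l/(1-t)$ increases.

Let $(J,P)$ be a variation of position and momentum, and put
$$\|J\|=\sum\rho_l|J_l|,\qquad\|P\|=\sum|P_l|/\rho_l.$$
The level $i$ term of the Hamiltonian has size $\rho_i^2m^2$. It depends on $z_l$ only for $l\le i$, and a derivative in $z_l$ costs at most a factor $C\rho_l/\rho_i$. Thus
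$$\dot J_l=\rho_l^{-2}g_l^{-1}P_l+O(\rho_l^{-1}m\|J\|),\qquad|\dot P_l|\lesssim\rho_l(m\|P\|+m^2\|J\|).\tag{2.4}$$

Suppose $J(0)=0$ and $\|P(0)\|=1$, and let $\Sigma=\sup\big(\|J\|/t+(1-t)\|P\|\big)$. Then $|\dot P_l|\lesssim\Sigma\rho_lm/(1-t)$. Integrate, using the two monotonicities and $\frac{t-s}{1-s}\le t$, to get
$$|P_l(t)-P_l(0)|\lesssim\frac{\delta_0\Sigma\rho_l(t)}{1-t},\qquad\rho_l(t)J_l(t)=t\,\frac{g_l(0)^{-1}P_l(0)}{\rho_l(0)}+O(\delta_0\Sigma t).$$
Hence $\Sigma\lesssim1$, and the differential of the exponential map is within $O(\delta_0)$ of an isometry.

Two short geodesics with the same endpoints have comparable $x_l(t)$, by (2.3). By the mean value theorem, their difference satisfies (2.4) with $m=m_1+m_2$. The same argument shows that $J(0)=J(1)=0$ forces $P(0)=0$. ∎

## 3. The smoothing estimate

From now on Laplacians act on half-densities, so that $L^2$ does not depend on the metric.

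Consider a smooth compact family of metrics. The ratios of the volume densities, and their parameter derivatives, are bounded and are constant along circle links. Their gradients are $O(1/\rho)$, where $\rho$ is the distance to the strata of codimension at least three. By Hardy's inequality, $\mathcal D^1$ is independent of the parameter, and the derivative $\Delta'$ is a bounded form on $\mathcal D^1$.

Let $f_\lambda$, for dyadic $\lambda\geq1$, be a bounded family in $C_c^\infty(0,\infty)$. If $\Phi_\lambda$ is $f_\lambda(\Lambda^2/\lambda^2)$ or its parameter derivative, then
$$\sum_\lambda\big(\|\Phi_\lambda u\|^2+\lambda^{-2}\|\Phi_\lambda u\|_1^2\big)\lesssim\|u\|^2.\tag{3.1}$$
Indeed, the Helffer–Sjöstrand formula writes the derivative as $\Psi_\lambda Y_\lambda\Psi_\lambda$, where $\Psi_\lambda=\lambda\Lambda(\Lambda^2+\lambda^2)^{-1}$ and $\|Y_\lambda\|\lesssim1$.

In a singular chart, let $L=L(x,y)$ be the Laplacian of the link, and put $N=L+(\dim Z-1)^2/4$. Fix a cutoff $\chi(x,y)$ that equals $1$ on a slightly smaller chart, in such a way that the smaller charts still form an atlas. Define recursively
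$$\mathcal V_X[u]=\sum_{\text{singular charts}}\iint\frac{\chi^2}{x^2}\Big(\|N^{1/4}u\|_{L^2(Z)}^2+\mathcal V_Z[u]\Big)\,dx\,dy,$$
with $\mathcal V=0$ in depth zero. In this definition we freeze all parameters in $N$, which changes the form only by a bounded factor. Hardy's inequality and induction give $\mathcal V_X\lesssim\Lambda^2$. On a circle, $N$ annihilates the constant mode, which is the mode for which Hardy's inequality fails.

**Proposition 6.** For $u\in\mathcal D^2$ and $E\in\mathbb R$,
$$\mathcal V_X[u]\lesssim\|u\|_{1/2}^2+\|(\Delta-E)u\|_{-1/2}^2.$$

*Proof.* We prove the following by induction on the depth, for every smooth compact family of metrics. There is a self-adjoint $B$, bounded on $L^2$ and on $\mathcal D^{1/2}$ and Lipschitz in the parameters in the $L^2$ operator norm, such that
$$i[\Delta,B]\ge\mathcal V_X-C\Lambda\quad\text{as forms on }\mathcal D^2.\tag{3.2}$$
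The proposition follows because $[\Delta,B]=[\Delta-E,B]$. In depth zero we take $B=0$.

Fix a dyadic $\lambda\ge1$. Call a form *negligible* if it is $O(\lambda\|u\|^2+\lambda^{-1}\|u\|_1^2)$. In particular, $\|u\|\|u\|_1$ is negligible.

*The radial commutant.* Work in one singular chart. If $Z$ is a circle, its constant mode is preserved by $\Delta$, and we discard it. Then $N\ge c>0$ and
$$\|u\|_1\approx\|D_xu\|+\|D_yu\|+\|x^{-1}N^{1/2}u\|.$$
Let $A=-i(x\partial_x+\frac12)$ and $N_0=N|_{x=0}$. We have
$$\Delta=\Delta_0+D_yk^{-1}D_y+x^{-2}(N-N_0)+V,\qquad\Delta_0=x^{-1}(A^2+N_0)x^{-1},$$
where $V$ is a real potential with $|V|\lesssim1/x$. The commutator of $V$ with any bounded self-adjoint operator is negligible, so we drop it.

Let $F(A)=\arctan(A/4\mu)$, with $\mu\ge1$ dyadic. The identity $x^{-1}F(A)=F(A-i)x^{-1}$ and its adjoint give
$$i[\Delta_0,F(A)]=x^{-1}\,\frac{A^2+N_0}2\log\frac{A^2+(4\mu+1)^2}{A^2+(4\mu-1)^2}\,x^{-1}\ \ge\ \frac{c\mu}{x^2}\,\frac{N_0}{N_0+\mu^2}.$$
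Let $U_t=e^{it\lambda x^2}$, let $\varpi\in C_c^\infty(\mathbb R)$ be a probability density, and set
$$a_\mu=\int U_t^*F(A)U_t\,\varpi(t)\,dt.$$
We use the identities
$$U_t\Delta_0U_t^*=\Delta_0-4t\lambda A+4t^2\lambda^2x^2,\qquad i\lambda[x^2,U_t^*FU_t]=-\partial_t(U_t^*FU_t).$$
Integration by parts in $t$ and operator monotonicity yield
$$i[\Delta_0,a_\mu]\ge\frac{c\mu}{x^2}\,\frac{N}{N+\mu^2}-C\lambda.\tag{3.3}$$
Moreover $\|a_\mu\|\le\pi/2$, and $\|a_\mu v\|_1\lesssim\|v\|_1+\lambda\|v\|$ in the chart. With $s=\log x$, the kernel of $a_\mu$ obeys
$$|a_\mu(x,x')|\lesssim\frac{e^{-4\mu|s-s'|}}{\sqrt{xx'}\,|s-s'|}\,\langle\lambda(x^2-x'^2)\rangle^{-2}.\tag{3.4}$$

Choose functions $\phi_\mu$ of $N(x,y)$, supported where $N\approx\mu^2$, with $\sum\phi_\mu^2=1$. Put
$$\Phi_\mu=\chi\phi_\mu,\qquad u_\mu=\Phi_\mu u,\qquad a=\sum_\mu\Phi_\mu a_\mu\Phi_\mu.$$
By (3.1), $a$ is bounded and Lipschitz in the parameters, and $\sum\|u_\mu\|_1^2\lesssim\|u\|_1^2$. Apart from (3.3), the form $i[\Delta,a]$ contains three kinds of terms.

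- Since $\partial_xk=O(x)$, we have $|k^{-1}(x)-k^{-1}(x')|\lesssim|x^2-x'^2|$. Schur's test and (3.4) give $\|[k^{-1},a_\mu]\|\lesssim1/\lambda$. This contributes $O(\lambda^{-1}\|D_yu_\mu\|^2)$.
- As a form on $\mathcal D^1(Z)$, the operator $x^{-2}(N-N_0)$ changes by $O(x^{-1}|s-s'|e^{|s-s'|})$ between $x$ and $x'$. Schur's test bounds its contribution by $C\mu^{-1}\|\mu u_\mu/x\|\|\mu u_\mu\|\lesssim\|u_\mu\|_1\|u_\mu\|$.
- $\Phi_\mu$ commutes with $N$. So its commutator with $\Delta$ contributes at most
$$C\big(\|a_\mu u_\mu\|\|\Phi_\mu'Du\|+\|Da_\mu u_\mu\|\|\Phi_\mu'u\|\big),$$
where $D$ and the prime denote derivatives in $(x,y)$.

By (3.1), all three sums over $\mu$ are negligible. Hence $i[\Delta,a]\ge c\chi^2x^{-2}N^{1/2}$, up to a negligible form.

*The link commutant.* Let $b(x,y)$ be the operator given by (3.2) for the family of links. It vanishes unless $Z$ is singular, and in that case $N\approx1+L$. Since $b$ is Lipschitz, up to a negligible form we have
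$$i[\Delta,\chi^2b]\ge\chi^2x^{-2}(\mathcal V_Z-CN^{1/2}).$$
To justify this, first replace $b$ by $(1+\epsilon L)^{-1}b(1+\epsilon L)^{-1}$, which is uniformly Lipschitz and preserves $\mathcal D^1(Z)$, and then let $\epsilon\to0$.

Sum $C_1a+\chi^2b$ over the charts, with $C_1$ large. This gives uniformly bounded and uniformly Lipschitz operators $B_\lambda$ such that
$$i[\Delta,B_\lambda]\ge\mathcal V_X-C(\lambda+\lambda^{-1}\Lambda^2).$$

*Summation in $\lambda$.* Now let $\phi_\lambda$ be functions of $\Lambda$, supported in $[\lambda/2,2\lambda]$, with $\sum\phi_\lambda=1$. Put
$$Y=\sum_{\lambda'\le\lambda/8}\ \sum_{m\ge0}\Lambda^{-2m-2}\phi_\lambda\mathcal V_X\phi_{\lambda'}\Lambda^{2m},\qquad B=C_2\sum_\lambda\phi_\lambda B_\lambda\phi_\lambda-i(Y-Y^*).$$
Each term of $Y$ has norm $O(4^{-m}\lambda'/\lambda)$. By Schur's test, $B$ is bounded on $L^2$ and on $\mathcal D^{1/2}$. It is Lipschitz by (3.1), whose constants for the normalized cutoffs grow polynomially in $m$.

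The sum in $m$ telescopes, so
$$[\Delta,Y]=\sum_{\lambda'\le\lambda/8}\phi_\lambda\mathcal V_X\phi_{\lambda'}.$$
Thus $Y$ supplies the far off-diagonal blocks of $\mathcal V_X$ exactly. The remaining blocks are dominated by $C_2\sum\phi_\lambda\mathcal V_X\phi_\lambda$. This proves (3.2). ∎

## 4. The cell calculus

### 4.1. Uniform metrics

On a flag model put $s_l=\log x_l$, $w_0=y_0$ and $w_l=(s_l,y_l)$. The dual variables are $\xi_l=(\sigma_l,\eta_l)$. Choose unit-scale product cutoffs $\chi_\alpha(s)$, $\alpha\in\mathbb Z^d$, with $\sum\chi_\alpha^2=1$. We call their supports *cells*.

A metric on $\mathbb R^n$ is *uniform, with rates* $\hbar_0\lesssim\hbar_1\lesssim\dots\lesssim\hbar_m=:\hbar$, if its symbol is
$$p=\sum_l\hbar_lG_l(w)[\xi_l],$$
where the $G_l$ are uniformly positive, bounded with all derivatives, and
$$|\partial^\beta G_l|\lesssim\hbar_l/\hbar_j\quad\text{whenever $\partial^\beta$ contains a derivative in $w_j$ with $j>l$.}\tag{4.1}$$

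Near the cell $\alpha$, the metric (2.1) agrees with a uniform metric $g_\alpha$ with rates $\hbar_l=\rho_l^{-2}|_{s=\alpha}$. To construct it, truncate each variable $s_l-\alpha_l$ in the coefficients. Condition (4.1) is the statement $\partial_{s_{l+1}}k_l=O(x_{l+1}^2)$. We write $\Delta_\alpha$ for its Laplacian. Quantities such as $\hbar$ always refer to the cell in question.

Define the *velocity* and the *normalized speed* by
$$\nu=(\hbar_l\xi_l)_l,\qquad S=\langle\nu/\hbar\rangle.$$
Let $\mathcal S^m$ be the class of standard symbols of order $m$ in the variables $(w,\nu/\hbar)$, with bounds uniform over the cells. Let $\operatorname{Op}$ be Weyl quantization, cut off to $|s-s'|\le1$. This is a Weyl–Hörmander calculus with uniform structure constants and Planck function $O(1/S)$, so the composition theorem and the sharp Gårding inequality apply [14, Chapter 18].

By (4.1), we have $\partial_\xi p\in\hbar\mathcal S^1$ and $\hbar_l\partial_{w_l}p\in\hbar^2\mathcal S^2$. So for $a\in\mathcal S^0$, every product of second derivatives in the Moyal remainder lies in $\hbar\mathcal S^0$. That is,
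$$i[\Delta,\operatorname{Op}(a)]-\operatorname{Op}(\{p,a\})\in\hbar\operatorname{Op}(\mathcal S^0),\qquad\{p,a\}\in\hbar\mathcal S^1.\tag{4.2}$$

Let $W=(W_\alpha(\xi))$ be positive weights that are comparable on neighbouring cells and satisfy $|\nabla W_\alpha|\lesssim W_\alpha$. Put
$$\mathbf W=\sum_\alpha\chi_\alpha W_\alpha(D)\chi_\alpha,\qquad\|u\|_W^2=\mathbf W[u],\qquad|||u|||_W=\|u\|_W+\|(\Delta-E)u\|_{W^*},$$
where $W^*$ denotes the dual norm. Operators whose symbols are bounded with all derivatives in $(w,\xi)$ are bounded in the norms $W$ and $W^*$.

The basic weight is
$$\omega=\Big(\hbar^2+\sum_l\hbar_l^2(|\eta_l|^2+x_l^2\sigma_l^2)\Big)^{1/2},$$
with $x_l$ frozen on each cell. Along the flow of $p$, we have $\omega\approx\rho_d^{-2}+|\dot z|$.

### 4.2. Reduction to the models

**Lemma 7.** There are finitely many flag models $M$ and linear maps $F\mapsto F_M$, bounded on every $L^{r'}$, with the following property. For $u\in\mathcal D^2$,
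$$\langle u,F\rangle=\sum_M\langle u_M,F_M\rangle,\qquad|||u_M|||_\omega\lesssim\|u\|_{1/2}+\|(\Delta-E)u\|_{-1/2},$$
where $u_M$ has bounded support in $z$, and $\nabla u_M,\ \rho_d^{-1}u_M\in L^2$.

*Proof.* Suppose first that no circle link occurs. Take $u_M=\chi u$, where $\chi(z)$ is a product of chart cutoffs. Take the $F_M$ to be the restrictions of $F$ to a measurable partition subordinate to the sets $\{\chi=1\}$.

Fix $z_0,\dots,z_{l-1}$. The map $u\mapsto(\chi_\alpha\chi u)_\alpha$ is bounded from $L^2(Z_l)$ to $\ell^2L^2$. By Hardy's inequality, it is also bounded from $\mathcal D^1(Z_l)$ to the corresponding space with Fourier weight $1+|\eta_l|+|\sigma_{l+1}|/x_{l+1}$. Interpolate, multiply by $\rho_l^{-2}$, integrate and sum over $l$. This gives
$$\|\chi u\|_\omega^2\lesssim\|u\|_{1/2}^2+\mathcal V_X[u].$$

The same interpolation, applied to $(v_\alpha)\mapsto\chi\sum\chi_\alpha v_\alpha$, gives $\|\chi v\|_{1/2}\lesssim\|v\|_\omega$. By duality, $\|\chi f\|_{\omega^*}\lesssim\|f\|_{-1/2}$.

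Finally, $[\Delta,\chi]$ is a combination of $\rho_l^{-2}D_{z_l}$ and $\rho_d^{-2}$ with uniformly smooth coefficients. So it is bounded from the norm $\omega$ to the norm $\omega^*$. Proposition 6 now gives the claim.

If $Z_d$ is a circle, we split off its constant mode before cutting off in $y_d$. The argument above applies to the other modes.

On the constant mode, replace $a^2d\varphi^2$ by $d\varphi^2$, and use $(x_d\cos\varphi,x_d\sin\varphi)$ as further components of $y_{d-1}$. Since $k$ is even in $x_d$, this gives a flag model of depth $d-1$. Since $a$ is even, the two Laplacians differ on this mode by a potential of size $O(\rho_{d-1}^{-2})$. The argument above therefore applies in depth $d-1$. ∎

### 4.3. Angular frequency and speed

Let $\phi_\mu$ be an inhomogeneous dyadic partition of unity, and put $u_\mu=\phi_\mu(D_{y_d})u_M$.

**Lemma 8.** The numbers $c_\mu=|||u_\mu|||_\omega$ satisfy $\sum c_\mu^2\lesssim|||u_M|||_\omega^2$. Moreover, let $K\geq1$, and let $e_\alpha$ be bounded in $\mathcal S^0$ and supported near the cell $\alpha$, where $S\approx K$. Then
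$$\sum_\alpha K\hbar\,\|\operatorname{Op}(e_\alpha)u_\mu\|^2\lesssim c_\mu^2.\tag{4.3}$$

*Proof.* In $\Delta$, only $\rho_d^{-2}D_{y_d}k_d^{-1}D_{y_d}$ and a potential of size $O(\hbar)$ depend on $y_d$. So the commutator of $\Delta$ with $\sum\pm\phi_\mu(D_{y_d})$ is $\hbar$ times an operator of order one in $y_d$. It is bounded from $\omega$ to $\omega^*$, uniformly in the signs. Averaging over the signs proves the first claim.

For bounded $K$, (4.3) follows from $\omega\ge\hbar$. For large $K$ we construct an escape function. Let a dot denote differentiation along the flow of $p$, and put
$$B_l=\rho_d^2\Big(\frac{\dot\rho_d}{\rho_d}-\frac{\dot\rho_l}{\rho_l}\Big)\quad(0\le l<d),\qquad Y=\rho_d^2\dot y,\qquad\Omega=\rho_d^2|\dot z|.$$
Then $\Sigma:=(|B|^2+|Y|^2)^{1/2}\approx|\nu|/\hbar$. By (2.2),
$$\rho_d^2\dot B_l=B_l^2+O(\Omega^2),\qquad\rho_d^2\tfrac d{dt}|Y|^2=O(\Sigma\Omega^2).$$

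The symbol $a=(K^2+\Sigma^2)^{-3/2}\sum_lB_l^3$ is bounded in $\mathcal S^0$. The Cauchy–Schwarz inequality gives
$$\rho_d^2\dot a=3\,\frac{(K^2+\Sigma^2)\sum B_l^4-(\sum B_l^3)^2}{(K^2+\Sigma^2)^{5/2}}+O\Big(\frac{\Omega^2}{K+\Sigma}\Big)\ge\frac{cK^2\Sigma^4}{(K+\Sigma)^5}-\frac{C\Omega^2}{\langle\Sigma\rangle}.$$
Hence
$$\dot a+C\rho_d^{-2}\Omega^2\langle\Sigma\rangle^{-1}-c\sum_\alpha K\hbar|e_\alpha|^2$$
is a nonnegative symbol in $\hbar\mathcal S^1$.

The middle term is a sum of components of $\dot z$ times symbols in $\mathcal S^0$, so its quadratic form on $u_\mu$ is $O(c_\mu^2)$. The form of $i[\Delta-E,\operatorname{Op}(a)]$ is also $O(c_\mu^2)$. No boundary term arises here, because $\operatorname{Op}(a)$ preserves the conditions $\nabla u,\ \rho_d^{-1}u\in L^2$. Now (4.2) and the sharp Gårding inequality give (4.3). ∎

## 5. The parametrices

For a uniform metric put
$$\mathcal N_t=\big(t^{-1}+t(\Delta-E)^2\big)^{-1},$$
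so that $\mathcal N_t\le(t/t')\mathcal N_{t'}$ for $t'\le t$. We say that $F$ has *velocity at most $v$* if $\widehat F$ is supported in $|\nu|\le v$. We always take $v\ge\hbar$.

### 5.1. Oscillatory integrals

We use two settings.

- **(A)** The metric is uniform, the geodesic segments have $\int|\dot w|$ small, and $R=2$.
- **(B)** The metric is a flag model. The segments start in the cell $\alpha$ and satisfy $\int|\dot z|\le\delta_0/2$ and $\int|\dot w|\lesssim\log R$. The rates and $\mathcal N_t$ refer to $g_\alpha$.

The symbol $\lessapprox$ allows a fixed power of $R$. Only finitely many derivatives are ever needed.

By (4.1), the Christoffel symbols in the coordinates $w$ are bounded with all derivatives. Parametrize a segment by $[0,1]$. Gronwall's inequality, in the norm $|\delta w|+|\delta\dot w|/\langle\dot w\rangle$, bounds the flow and its derivatives by $\exp(C+C\int|\dot w|)\lessapprox1$. By Lemma 5, or by the inverse function theorem in setting (A), the inverse of the exponential map obeys the same bounds. They persist on an $R^{-C}$-neighbourhood of the pairs of endpoints considered.

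Let $\mathsf d(w,w')$ be the length of the segment from $w'$ to $w$, and put $\psi=\mathsf d^2/4\tau$. The first derivatives of $\psi$ are, up to sign, the momenta at the two ends. Therefore
$$|\partial^\beta\psi|\lessapprox(\tau\hbar_l)^{-1}\quad\text{whenever $\partial^\beta$ contains a derivative in $w_l$ or $w_l'$.}\tag{5.1}$$

For an amplitude $b(\tau,w,w')$, let $I_\tau(b)$ have kernel $(4\pi i\tau)^{-n/2}e^{i\psi}\Theta^{-1/2}b$ with respect to Riemannian measure. Put
$$\mathcal G(b)=\int_0^\infty e^{i\tau E}I_\tau(b)\,d\tau.$$
Hadamard's computation gives
$$i(\Delta-E)\mathcal G(b)=b(0,w,w)+\mathcal G(\mathcal Tb+\mathcal Lb).\tag{5.2}$$
Here $\mathcal T=\partial_\tau+\tau^{-1}\mathsf d\,\nabla\mathsf d\cdot\nabla$ differentiates along the trajectory. The operator $\mathcal L$ is $\hbar$ times a second order operator whose coefficients are $\lessapprox1$ with their derivatives. The analogous identity holds in $w'$.

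Suppose that $b$ is compactly supported in $\tau$, and has uniformly bounded supremum and total variation in $\tau$. Then $I_\tau(b)$ satisfies (1.2) with $\kappa=1$, *with no power of $R$*.

Indeed, the first bound holds because $\Theta\approx1$. For the second, substitute $\tau=t^2/\lambda^2$. The integral becomes $\lambda^{-1}$ times an oscillatory integral with amplitude $b$ and phase
$$t^2+\frac{\lambda^2\mathsf d^2}{4t^2}+2s\log t.$$
The second derivative of this phase is at least $1$ for $t^2\ge2|s|$, so van der Corput's lemma applies.

**Lemma 9.** Let $b$ be supported in $\tau\approx t$, where $t\hbar\lesssim1$. Suppose that $b$ and its derivatives in $(\log\tau,w,w')$ are $\lessapprox1$. Then
$$\|I_\tau(b)\|\lessapprox1,\qquad\|\mathcal G(b)F\|^2\lessapprox t\,\mathcal N_t[F].\tag{5.3}$$
In setting (A), suppose also that $b$ vanishes on the diagonal and that $F$ has velocity at most $v$, where $tv\lesssim1$. Then
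$$\|\mathcal G(b/\tau)F\|^2\lesssim v^2t\,\mathcal N_t[F].\tag{5.4}$$

*Proof.* Rescale $w_l$ and $w_l'$ by $(\tau\hbar_l)^{-1/2}$. By (5.1), all derivatives of $\psi$ of order at least two are then $\lessapprox1$. The inverse of the mixed Hessian is $\lessapprox1$ because $\Theta\approx1$.

Localize $w$ and $w'$ to boxes of side $R^{-C}$ in the original variables, on which the mixed Hessian is nearly constant. Each box interacts with at most $R^C$ others. Decompose further into unit cubes in the rescaled variables. Integration by parts and the Cotlar–Stein lemma give the first bound, as in [3].

Hence $\|\mathcal G(b)\|\lessapprox t$. Identity (5.2) in $w'$ gives $\|\mathcal G(b)(\Delta-E)\|\lessapprox1$. These two bounds imply the second part of (5.3).

If $b$ vanishes on the diagonal, it is a combination of the functions $\tau\hbar_l\partial_{w_l'}\psi$ with smooth bounded coefficients. Integrating by parts, we get
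$$\mathcal G(b/\tau)=\sum_l\mathcal G(b_l)\,\hbar_lD_{w_l}+\hbar\,\mathcal G(\tilde b),$$
with amplitudes of the same kind. After a cutoff to $|\nu|\le2v$, the multiplier $\hbar_lD_{w_l}/v$ is bounded, and by (4.2) its commutator with $\Delta$ is $O(v)$. Therefore $\mathcal N_t[\hbar_lD_{w_l}F]\lesssim v^2\mathcal N_t[F]$, which proves (5.4). ∎

### 5.2. An energy identity

We shall terminate each ray after it has accumulated a fixed amount of $\int W\,dt$. An auxiliary variable $\theta$ records this amount. Fix a real function $\zeta\in C_c^\infty(-\infty,1)$ with $\int_0^1\zeta=1$.

**Lemma 10.** Suppose that $v_\theta$, $0\le\theta\le1$, satisfies $v_1=0$ and
$$i(\Delta-E)v_\theta=\zeta(\theta)F+\mathbf W\partial_\theta v_\theta+e_\theta.$$
Then
$$\mathcal E:=4\int_0^1(1+\theta)\zeta(\theta)\operatorname{Re}\langle v_\theta,F\rangle\,d\theta+17\sup_\theta\|e_\theta\|_{W^*}^2$$
is nonnegative, and $|\langle u,F\rangle|^2\lesssim|||u|||_W^2\,\mathcal E$.

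*Proof.* Pair the equation with $2(1+\theta)v_\theta$, take real parts and integrate:
$$\|v_0\|_W^2+\int_0^1\|v_\theta\|_W^2\,d\theta=2\int_0^1(1+\theta)\operatorname{Re}\langle\zeta F+e_\theta,v_\theta\rangle\,d\theta.$$
By Cauchy–Schwarz, $\mathcal E$ dominates the left side plus $\sup\|e_\theta\|_{W^*}^2$. Integrating the equation itself gives
$$F=i(\Delta-E)\int_0^1v_\theta\,d\theta+\mathbf Wv_0-\int_0^1e_\theta\,d\theta.$$
Pair this with $u$. ∎

### 5.3. The short time parametrix

Let $V$ be the initial velocity of the trajectory that runs from $w'$ to $w$ in time $\tau$. Let $\chi_0$ be a radially decreasing cutoff with small support, equal to $1$ near the origin. Note that $\chi_0(\tau V)$ depends only on $(w,w')$. We abbreviate it to $\chi_0$.

**Proposition 11.** For a uniform metric and $Tv\lesssim1$, there is a dispersive form $\mathcal M$ of size $1$ such that $\mathcal N_T[F]\le\mathcal M(E)[F]$ for all $E$ and all $F$ of velocity at most $v$.

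*Proof.* After decreasing $T$ by a fixed factor, we may assume that $Tv$ is small. Apply Lemma 10 with
$$\mathbf W=1/T,\qquad v_\theta=\mathcal G\big(\zeta(\theta+\tau/T)\chi_0\big)F.$$
By (5.2), the error is $e_\theta=\mathcal G\big(\zeta(\theta+\tau/T)(\mathcal T+\mathcal L)\chi_0\big)F$. Decompose it dyadically in $\tau$ and use Lemma 9. This gives
$$\mathcal N_T[F]\le\mathcal M_T(E)[F]+C(Tv)^2\sum_{j\ge0}2^{-j/2}\mathcal N_{2^{-j}T}[F],$$
where $\mathcal M_T$ is dispersive of size $1$.

For small $Tv$, the coefficients in the last sum add up to at most $\frac12$. Substitute the inequality into itself repeatedly. The remainder tends to zero because $\mathcal N_t\le t$. We obtain a combination of the forms $\mathcal M_{2^{-j}T}$ whose coefficients add up to at most $2$. ∎

### 5.4. The long time parametrix

Fix a small $\delta>0$. On a flag model, for $R\ge4$ and $K\ge1$, put
$$W_\alpha=\delta^{-1}\Big(\omega^2+\frac{|\nu|^2}{\log^2R}+K^2\hbar^2\Big)^{1/2}.\tag{5.5}$$

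**Proposition 12.** There is a constant $C_0$ such that the following holds for $K\ge R^{C_0}$. Let $Q=\sum\chi_\alpha q_\alpha(D)\chi_\alpha$, where the $q_\alpha$ are real multipliers, supported in $S\le KR$ and uniformly bounded on $L^1$. Then there is a nonnegative dispersive form $\mathcal M$ of size $1$ such that
$$|\langle u,QF\rangle|^2\lesssim|||u|||_W^2\,\mathcal M(E)[F].$$

*Proof.* By continuity we may assume that $F$ is supported in finitely many cells. Write $QF=\sum\chi_\alpha F_\alpha$, where $F_\alpha=q_\alpha(D)\chi_\alpha F$.

*The amplitude.* Fix $\alpha$, and put $v=KR\hbar$ and $T=(KR^2\hbar)^{-1}$. Let $\varpi$ be a rescaled smooth probability density on $[T,2T]$, and let $\varkappa(\tau)=\int_\tau^\infty\varpi$. Let $A_t$ be the integral of $W=\sum\chi_\beta^2W_\beta$ along the trajectory, from time $t$ to time $\tau$. Define $b_\theta=b_\theta'+b_\theta''$ by
$$b_\theta'=\zeta(\theta)\varkappa(\tau)\chi_0(\tau V),\qquad b_\theta''=\int_0^\tau\chi_0(tV)\,\zeta(\theta+A_t)\,\varpi(t)\,dt.$$

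The first term belongs to setting (A). On the support of the second, $A_t\le1$ for some $t\in[T,2T]$ with $|tV|$ small. By (5.5), the second term therefore belongs to setting (B). It is supported in $T\le\tau\lessapprox T$, and its derivatives are $\lessapprox1$.

Fix $(w,w')$ and parametrize the geodesic by $[0,1]$. Then $A_t$ is the integral of $\tau W$ over $[t/\tau,1]$, and $\tau W$ increases with $\tau$. So $A_t$ is monotone in $\tau$. The factor $\chi_0(\min(t,\tau)V)$ is monotone too. Hence $b_\theta$ has uniformly bounded variation in $\tau$.

Set $v_\theta=\sum_\alpha\mathcal G(b_\theta)\chi_\alpha F_\alpha$. We have
$$\mathcal Tb_\theta=\zeta\varkappa\,\mathcal T\chi_0+W\partial_\theta b_\theta''.$$
So $v_\theta$ satisfies the equation of Lemma 10 with source $QF$. The error $e_\theta$ is the sum over $\alpha$ of the following operators, applied to $\chi_\alpha F_\alpha$:
$$\zeta\,\mathcal G\big(\varkappa(\mathcal T+\mathcal L)\chi_0\big),\qquad-\zeta'\,\mathbf W\mathcal G(\varkappa\chi_0),\qquad\mathcal G(\mathcal Lb_\theta''+W\partial_\theta b_\theta'')-\mathbf W\mathcal G(\partial_\theta b_\theta'').\tag{5.6}$$

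*The first two errors.* Consider a dyadic piece $\tau\approx t\lesssim T$. Since $W\ge K\hbar$, Lemma 9 bounds the squared $W^*$ norm of the first error by
$$C(K\hbar)^{-1}v^2t\,\mathcal N_t[F_\alpha]=C(t/T)\,\mathcal N_t[F_\alpha].$$
For the second, note that $\hbar_lD_{w_l}$ applied to $I_\tau$ produces $\tau^{-1}$ times an amplitude vanishing on the diagonal, plus $O(\hbar)$. Since $W\lesssim|\nu|+K\hbar$, Lemma 9 gives the smaller bound $Cvt\,\mathcal N_t[F_\alpha]$.

*The third error.* Write $W_\beta(D)=K\hbar\,\widetilde W(\epsilon D)$, where $\epsilon_l=\hbar_l/(K\hbar)$. The first order symbol $\widetilde W$ has seminorms $\lessapprox1$. Its convolution kernel, in a variable $\eta$, is a distribution of fixed order that decreases rapidly at infinity. Cutting the kernel off smoothly to $|\eta|\le K^{1/2}$ changes $W_\beta(D)$ by an operator of norm $\lessapprox\hbar$.

The truncated operator moves supports by $O(K^{-1/2})$, so it stays within the domain of $\psi$. By (5.1) and $\tau\ge T$,
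$$|\psi(w+\epsilon\eta)-\psi(w)-\epsilon\eta\cdot\partial_w\psi|\lessapprox K^{-1}\langle\eta\rangle^2,$$
and the same holds for the derivatives of this expression. Thus the truncated operator multiplies the amplitude by $W_\beta(\partial_w\psi)$, up to an amplitude that is $\lessapprox\hbar$ with its derivatives. The amplitude $\mathcal Lb_\theta''$ has this size as well.

By (5.3), the squared $W^*$ norm of the third error is therefore
$$\lessapprox(K\hbar)^{-1}\hbar^2T\,\mathcal N_T[F_\alpha]\le K^{-2}\mathcal N_T[F_\alpha].$$
Each such error is supported within distance $O(\log R)$ of its cell. If $C_0$ is large, the factor $K^{-2}$ absorbs both the overlap and all powers of $R$.

*Conclusion.* Altogether,
$$\sup_\theta\|e_\theta\|_{W^*}^2\lesssim\sum_\alpha\sum_{j\ge0}2^{-j/2}\mathcal N_{2^{-j}T}[F_\alpha].$$
By Proposition 11, this is dominated by a dispersive form of size $1$. The first term of $\mathcal E$ in Lemma 10 is also such a form, because $b_\theta$ has bounded variation, and its operator $\mathcal K(0)$ is a multiple of $Q^2$. In both cases, the multipliers $q_\alpha(D)$ and the sum over cells preserve $L^1\to L^\infty$ bounds. The sum of the two forms dominates $\mathcal E\ge0$. ∎

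## 6. The true resolvent

*Proof of Theorem 2.* Up to constants, $\mathcal N(E)[F]^{1/2}$ is the norm dual to $\|u\|_{1/2}+\|(\Delta-E)u\|_{-1/2}$. Let
$$P_\mu F=\tilde\phi_\mu(D_{y_d})F_M,$$
where $\tilde\phi_\mu$ is a dyadic cutoff equal to $1$ on the support of $\phi_\mu$. The Littlewood–Paley inequality in $y_d$ gives (1.3).

By Lemmas 7 and 8 and the Cauchy–Schwarz inequality in $\mu$, it suffices to prove
$$|\langle u_\mu,G\rangle|\lesssim c_\mu\sum_{j\ge0}\mathcal M_{j,\mu}(E)[G]^{1/2}.\tag{6.1}$$

*The decomposition.* Fix a small $\epsilon>0$, and suppose first that $\mu$ is large. Let $J=\lfloor\epsilon\log_2\mu\rfloor$, let $\phi_K(S)$ be a dyadic partition of unity, and put
$$q_i=\sum_K\big(1-|J^{-1}\log_2K-i|\big)_+\,\phi_K(S),\qquad Q_i=\sum_\alpha\chi_\alpha q_i(D)\chi_\alpha.$$
Summation by parts shows that the $q_i(D)$ are uniformly bounded on $L^1$.

Let $i_1$ be the least integer with $2^{i_1J}\ge\mu^2$. Since $S\ge\mu/2$ on the Fourier support of $u_\mu$, only $O(1/\epsilon)$ of the $Q_i$ with $i\le i_1$ act nontrivially on $u_\mu$. The remainder $1-\sum_{i\le i_1}Q_i$ is a combination, with bounded coefficients, of the operators $\sum_\alpha\chi_\alpha\phi_K\chi_\alpha$ with $K\ge\mu^2$.

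*Moderate speeds.* Fix one of these indices $i$. Put $\widetilde Q=\sum_{|i'-i|\le2}Q_{i'}$, and define $\tilde q$ in the same way. Then $\tilde q$ is supported in $K\le S\le KR$, where
$$K=2^{(i-3)J-1},\qquad R=2^{6J+2}.$$
For small $\epsilon$ and large $\mu$, we have $K\ge\mu^{1/2}\ge R^{C_0}$. We claim that, with the weight (5.5),
$$|||\widetilde Qu_\mu|||_W\lesssim c_\mu.\tag{6.2}$$

Split $\widetilde Qu_\mu$ into $O(J)$ almost orthogonal pieces with $S\approx K'$. On each piece, $W\approx\omega+K'\hbar/J+K\hbar$. By (4.3),
$$\|\widetilde Qu_\mu\|_W^2\lesssim c_\mu^2\Big(1+\sum_{K'}\Big(\frac1J+\frac K{K'}\Big)\Big)\lesssim c_\mu^2.$$

The first derivatives of the symbol of $\widetilde Q$ gain a factor $1/J$. This includes the derivatives in $w$, because $\sum\chi_\alpha^2=1$. By (4.2) and (4.3),
$$\|[\Delta,\widetilde Q]u_\mu\|_{W^*}^2\lesssim c_\mu^2\Big(1+\sum_{K'}\frac1J\Big)\lesssim c_\mu^2.$$
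Finally, $\|\widetilde Q(\Delta-E)u_\mu\|_{W^*}\lesssim c_\mu$ because $W\ge\omega$. This proves (6.2).

Proposition 12 now bounds $\langle\widetilde Qu_\mu,Q_iG\rangle$ by a term of (6.1) with $j=0$. What is left is
$$\langle(1-\widetilde Q)u_\mu,Q_iG\rangle=\sum_\alpha\langle u_\alpha,\tilde q\chi_\alpha G\rangle,\qquad u_\alpha=q_i\chi_\alpha(1-\widetilde Q)u_\mu.$$
The symbols of $q_i\chi_\alpha$ and $1-\widetilde Q$ have disjoint supports, so their composition is $O(K^{-2})$ in $\mathcal S^{-2}$. Hence
$$\sum_\alpha\big(T^{-1}\|u_\alpha\|^2+T\|(\Delta_\alpha-E)u_\alpha\|^2\big)\lesssim c_\mu^2\tag{6.3}$$
with $T=(KR\hbar)^{-1}$. Proposition 11, applied on each cell, gives another term with $j=0$.

*High speeds.* Let $K=2^j\mu^2$, $u_\alpha=\phi_K\chi_\alpha u_\mu$ and $T=(K\hbar)^{-1}$. Then (6.3) follows from (4.2), (4.3) and the bound $\omega\lesssim K\hbar$ on the support of $\phi_K$.

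In $g_\alpha$, regard $y_d$ as a separate, deepest level, and increase its rate from $\hbar$ to $2^j\hbar$. No other block depends on $y_d$, so the new metric is uniform. Its Laplacian differs from $\Delta_\alpha$ by $(2^j-1)\hbar$ times a second order operator in $y_d$. On functions with $|\eta_d|\lesssim\mu$, this difference has norm $O(2^j\hbar\mu^2)=O(1/T)$. So (6.3) holds for the new metric too.

We have
$$\langle u_\alpha,\chi_\alpha G\rangle=\langle u_\alpha,\tilde\phi_K(S)\tilde\phi_\mu(D_{y_d})\chi_\alpha G\rangle.$$
For the new metric, the last function still has velocity $O(1/T)$. Proposition 11 therefore applies. The resulting form in $G$ is nonnegative, since it dominates $\mathcal N_T$ evaluated on this function.

The new volume density is $2^{-j\dim y_d/2}$ times the old one. Returning to the true metric leaves the $L^2$ bounds of half-density operators unchanged, and multiplies their $L^1\to L^\infty$ bounds by this factor. Since $\dim y_d\ge1$, the sum over the cells is a dispersive form of size $2^{-j/2}$.

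For bounded $\mu$, use this argument for all $K\ge\mu^2$. Treat the finitely many $K<\mu^2$ in the same way, without changing the metric. This proves (6.1). ∎

## 7. Application to Schrödinger and wave equations

If a dispersive form is nonnegative, then $\mathcal K$ is positive definite. Consequently
$$\mathcal K(t-t')=U(t)U(t')^*,\qquad\|U(t)\|\lesssim1,\qquad\int\mathcal M(E)\,dE=2\pi\mathcal K(0),\tag{7.1}$$
where $U(t)$ maps an auxiliary Hilbert space to $L^2$.

The space $X$ is Ahlfors regular and satisfies a scale-invariant Poincaré inequality [1, §§2–3]. Its heat kernel therefore has Gaussian upper bounds. These give the Bernstein and Littlewood–Paley inequalities for $\Delta$; see [12].

### 7.1. The Schrödinger equation

By (1.2), (7.1) and the theorem of Keel and Tao [17, Theorem 1.2], rescaled in time, a nonnegative form of size $\kappa$ satisfies
$$\int\mathcal M(E)[\widehat G(E)]\,dE\lesssim\kappa^{2\gamma}\|G\|_{L^{q'}L^{r'}}^2.$$
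Here the hat is the Fourier transform in time. Insert this in (1.4). Sum in $\mu$ using (1.3) and $q'\le2$, and then sum the geometric series in $j$. We get
$$\int\mathcal N(E)[\widehat F(E)]\,dE\lesssim\|F\|_{L^{q'}L^{r'}}^2.$$
By Plancherel's theorem, this is the dual of (1.5).

For $f$ of frequency $\lambda$, apply (1.5) to $e^{it\Delta}f$ cut off to a time interval of length $1/\lambda$. Summing over $O(\lambda)$ intervals and using the Littlewood–Paley inequality completes the proof of Theorem 3(i).

*Proof of Corollary 4.* Let $u=e^{it\Delta}f$, and let $\chi=1$ near the non-Euclidean part of $\mathcal X$. After a cutoff in time, $\chi u$ may be regarded as a function on a compact space, obtained by closing up the Euclidean end into a torus. Local smoothing bounds the right side of (1.5) for this function.

The function $(1-\chi)u$ solves the Euclidean equation with a compactly supported source in $L^2H^{-1/2}$. Such solutions satisfy the Strichartz estimates on bounded time intervals; see [21], and [15] for the endpoint. ∎

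### 7.2. The wave equation

Low frequencies are covered by Bernstein's inequality. Let $f$ have frequency in $[\lambda/2,2\lambda]$, with $\lambda$ large. Take $0\le\beta\in C_c^\infty(0,\infty)$ equal to $1$ on $[\frac18,8]$, and put $\beta_\lambda=\beta(\Delta/\lambda^2)$.

Let $u=\varrho(t)e^{it\sqrt\Delta}f$, where $\widehat\varrho\in C_c^\infty(-1,1)$ and $|\varrho|\ge1$ on $[0,1]$. Each value of $\widehat u$ lies in a unit spectral cluster. Hence
$$\Big|\int\langle u,F\rangle\,dt\Big|^2\lesssim\|f\|^2\int\beta(E/\lambda^2)\,\mathcal N(E)[\beta_\lambda\widehat F(\sqrt E)]\,dE.$$
The $j$th term of (1.4) leads to convolution in time with the positive definite kernel
$$T_j(t)=\beta_\lambda\sum_\mu P_\mu^*\Big(\int m(t,\tau)\mathcal K_{j,\mu}(\tau)\,d\tau\Big)P_\mu\beta_\lambda,\qquad m(t,\tau)=\int e^{it\sqrt E+i\tau E}\beta(E/\lambda^2)\,dE.$$
By (7.1), the operators in parentheses, and hence $T_j(t)$, are uniformly bounded on $L^2$.

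Stationary phase gives $|m|\lesssim\lambda^2\langle\lambda t\rangle^{-1/2}$ when $|\tau|\approx|t|/\lambda$. Elsewhere, $|m|\lesssim\lambda^2(1+\lambda^2|\tau|+\lambda|t|)^{-N}$ for every $N$. We split the integral at $|\tau|=2^{-j/2n}\lambda^{-2}$.

- The inner part has $L^2$ norm $O(2^{-j/2n}\langle\lambda t\rangle^{-N})$. We sum in $\mu$ and then apply Bernstein's inequality to both factors $\beta_\lambda$.
- The outer part is bounded on $L^2$. By (1.2), its $L^1\to L^\infty$ norm is $O(2^{-j/4}\lambda^n\langle\lambda t\rangle^{-(n-1)/2})$. We interpolate, and then sum in $\mu$ using (1.3).

Thus, for every $2<r<\infty$ and some $c=c(r)>0$,
$$\|T_j(t)\|_{L^{r'}\to L^r}\lesssim2^{-cj}\lambda^{2n\gamma}\langle\lambda t\rangle^{-(n-1)\gamma}.$$
Away from the endpoint, the Hardy–Littlewood–Sobolev and Young inequalities show that convolution with $T_j$ maps $L^{q'}L^{r'}$ to $L^qL^r$ with norm $O(2^{-cj}\lambda^{2n\gamma-2/q})$.

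At the endpoint $q=2$, $(n-1)\gamma=1$, choose $r<r_1<\infty$. The abstract theorem [17, Theorem 10.1], applied to the couple $(L^2,L^{r_1'})$, gives the same bound with a different $c>0$. Summation in $j$ and the Littlewood–Paley inequality prove Theorem 3(ii).

### 7.3. Spectral clusters

For a nonnegative form of size $\kappa$, consider the analytic family
$$T_z=\frac1{\Gamma(z+1)}\int_0^\infty\tau^ze^{i\tau\lambda^2}\mathcal K(\tau)\,d\tau.$$
For $-1<\operatorname{Re}z<0$,
$$T_z=\frac1{2\pi}\int\big(0+i(E-\lambda^2)\big)^{-z-1}\mathcal M(E)\,dE.$$
By positivity and (7.1), this extends to $\operatorname{Re}z=-1$ with $L^2$ norm $O(e^{\pi|\operatorname{Im}z|})$. On $\operatorname{Re}z=\frac{n-1}2$, (1.2) bounds the $L^1\to L^\infty$ norm by $C\kappa\lambda^{-1}e^{\pi|\operatorname{Im}z|}$.

Since $\mathcal M(\lambda^2)=T_0+T_0^*$, Stein's interpolation theorem gives
$$\|\mathcal M(\lambda^2)\|_{L^{r'}\to L^r}\lesssim(\kappa/\lambda)^{\frac2{n+1}},\qquad r=\frac{2(n+1)}{n-1}.$$
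By Theorem 2,
$$\|\mathbf 1_{[\lambda,\lambda+1]}(\sqrt\Delta)F\|^2\lesssim\lambda\,\mathcal N(\lambda^2)[F]\lesssim\lambda^{\frac{n-1}{n+1}}\|F\|_{L^{r'}}^2.$$
This is (iii) at the critical exponent. Smaller $r$ follow by interpolation with $L^2$, and larger $r$ by Bernstein's inequality. The proof of Theorem 3 is complete. ∎
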